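# The size of nets in intrinsic homotopy theory, with applications to spheres of normed spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** The intrinsic homotopy groups of a simplicial complex, or of a metric space at a given resolution, are defined by nets, which are maps from an $n$-dimensional grid. We determine how large the grid must be. In euclidean spheres, at angular resolution $\theta<\pi/2$, the least side of a non-trivial $n$-net is asymptotic to $(\log n)/\lambda$, where $\cosh\lambda\cos\theta=1$. A logarithmic lower bound holds in every finite-dimensional complex.

The same method shows that a Banach space with Property (H) of Kasparov and Yu contains no expanders. In particular $c_0$ fails this property, which answers their question. In the opposite direction, the unit sphere of every $n$-dimensional normed space has a homeomorphism $\Phi$ onto the euclidean sphere with $|\Phi x-\Phi y|^2\le 7\log(2n)\,\|x-y\|$, and the order $\log n$ is optimal.

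**Mathematics Subject Classifications (2020).** 55U10, 55Q05, 46B80, 46B85, 46B70, 05C48.

**Key words:** Simplicial complex, homotopy groups, Vietoris–Rips complex, maximal correlation, expander, Property (H), complex interpolation.

## Introduction

An *$n$-net* in a pointed simplicial complex $X$ labels the points of $\mathbf Z^n$ with vertices of $X$. The corners of each unit cube must go to a simplex, and all points outside some cube of side $L$ must go to the base point. Grandis [Gr] built the homotopy groups of $X$ out of nets and identified them with the classical ones. For a metric space $M$, the complex $t_\varepsilon M$ of finite subsets of diameter $\le\varepsilon$ (the Vietoris–Rips complex, cf. [AFV]) gives the groups $\pi_n^\varepsilon(M)$ at resolution $\varepsilon$, which he proposed as a tool for image analysis.

These groups record what a grid with short edges can detect. No bound on the side $L$ will serve for all classes, because of long loops ([Gr], 6.5). We study the opposite question: how large must a grid be to detect anything at all in dimension $n$?

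For euclidean spheres the answer is exact, at every resolution below a right angle.

**Theorem A** (2.1). *Let $0<\theta<\pi/2$ and $\cosh\lambda\cos\theta=1$, with $\lambda>0$. The least side of a non-trivial $n$-net in a euclidean sphere of any dimension, at angular resolution $\theta$, is $(1+o(1))(\log n)/\lambda$.*

At $60^\circ$, for instance, the side is about $0.76\log n$. The lower bound has a purely combinatorial counterpart, which does not involve the number of vertices.

**Theorem B** (2.5). *In a simplicial complex of dimension $d$, every $n$-net of side $L$ is trivial when $n\ge(2d+4)^{2L+3}$.*

A net in a metric space is a discrete form of a uniformly continuous map on an $\ell_\infty$-cube, so our question meets a problem in Banach space geometry. A Banach space has *Property (H)*, roughly, if its sphere has a uniformly continuous map to the Hilbert sphere which is of degree one in finite dimensions (3.1). Kasparov and Yu [KY] proved the Novikov conjecture for groups which embed coarsely in such a space. They asked whether $c_0$ has the property; a positive answer would have proved the conjecture for all countable groups. W.B. Johnson asked the related question whether there are equi-uniformly continuous homeomorphisms $S(\ell_\infty^n)\to S(\ell_1^n)$. Both answers are negative (2.4, 3.4), and the obstruction is general.

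**Theorem C** (3.3, 3.4). *A Banach space with Property (H), or with its rational form, contains no expanders. Hence it has finite cotype, and there are finitely generated groups which embed coarsely in no such space.*

Finally, the $\ell_\infty$-norm is the worst of all norms, up to a constant factor.

**Theorem D** (4.3). *The unit sphere of every normed space of dimension $n\ge4$ has an odd homeomorphism $\Phi$ onto $\mathbf S^{n-1}$ with $|\Phi x-\Phi y|^2\le7\log(2n)\,\|x-y\|$. For $\ell_\infty^n$, no essential map to a euclidean sphere allows a factor $o(\log n)$.*

The lower bounds come from averaging. We replace a map by its mean over a random perturbation, chosen so that the mean never vanishes and yet the perturbation almost always leaves the cube. The upper bound in Theorem D comes from Harnack's inequality.

Several ingredients have earlier sources. The tensorisation of maximal correlation is due to Witsenhausen [Wi], and the role of exponential tails for concentration in the sup-norm to Bobkov and Houdré [BH]. Expanders as obstructions to embeddings go back to Gromov [Gv]. Centring a distribution by a degree argument occurs in [Oz] and [ANN], for homeomorphisms with estimates in both directions. Here we need only the forward estimate and the homotopy class. Enflo's theorem [En] excludes estimates in both directions for $\ell_\infty^n$, and [BGL] answers Johnson's question under extra hypotheses on the maps. We know of no earlier unconditional answer, although very recent preprints may have escaped us.

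The map of Theorem D is of the kind introduced by Daher [Da]. Its quantitative version in [ANN] is two-sided and loses a factor exponential in about $\sqrt{\log n}$. Our one-sided estimate yields Naor's average John theorem [Na], with all the embeddings obtained as translates of a single homeomorphism (4.4). Note also that our nets constrain the diagonals of the grid; the theory in which only the edges are constrained (cf. [CK]) is a different one.

*Notation.* The euclidean norm is $|\cdot|$, and $S(V)$ is the unit sphere of a normed space $V$. The euclidean sphere $\mathbf S^m$ carries the angular metric. A map is *essential* if it is not null-homotopic. Logarithms are natural, and $\operatorname{Var}Z=\mathbf E|Z-\mathbf EZ|^2$. Formula (1) of 1.4 is cited as 1.4.1.

## 1. Nets and random edges

After recalling nets, we construct the random pair of neighbouring grid points over which they will be averaged.

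**1.1. Nets.** Let $X$ be a simplicial complex with base vertex $*$ and geometric realisation $|X|$. As in [Gr], its simplices are called *linked* sets.

An *$n$-net* is a mapping $a:\mathbf Z^n\to X$ which takes every elementary cube $\prod_k\{i_k,i_k+1\}$ to a linked set, and equals $*$ outside a finite set. It has *side* $L$, a positive integer, if after an integral translation it equals $*$ outside the open cube $]0,L[^n$. A net in $t_\varepsilon M$ thus takes points at $\ell_\infty$-distance $\le1$ to points at distance $\le\varepsilon$.

Let $\hat a:\mathbf R^n\to|X|$ be the extension which is affine in each variable on every unit cube. We view it as a map on the sphere $\mathbf R^n\cup\{\infty\}$. By [Gr], 6.6, the assignment $a\mapsto\hat a$ is an isomorphism from the intrinsic group $\pi_n(X)$ to $\pi_n(|X|)$. So $a$ is *trivial* if and only if $\hat a$ is null-homotopic.

The homotopies used below to deform extensions of nets all equal $*$ outside a compact set. For example, precomposing $\hat a$ in each coordinate with a continuous, non-decreasing surjection $\mathbf R\to\mathbf R$ does not change its class, since this surjection can be deformed linearly to the identity.

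**1.2. Lemma: Nets in a sphere.** Let $\theta<\pi/2$ and $K=t_\theta\mathbf S^m$. The linear map $p:|K|\to\mathbf R^{m+1}$ avoids $0$. A net $a$ in $K$ is trivial if and only if $p\hat a$ is null-homotopic in $\mathbf R^{m+1}\setminus0$.

**Proof.** (This is a special case of known results, cf. [LMO].) Two convex combinations of a linked set have norm $\le1$ and inner product $\ge\cos\theta>0$. Thus $p$ avoids $0$, and the normalised convex hull of a linked set has diameter $\le\theta$.

It suffices to show that a simplicial map $\alpha$ from a triangulated $n$-sphere to $|K|$ is null-homotopic if $p\alpha$ is. Extend $p\alpha/|p\alpha|$ to a map $\beta:D^{n+1}\to\mathbf S^m$. Triangulate the disc finely, refining the given triangulation of its boundary. The values of $\beta$ at the vertices then define a simplicial map $\beta':D^{n+1}\to|K|$.

On an original boundary simplex $\tau$, both $\alpha$ and $\beta'$ use only vertices in the normalised convex hull of $\alpha(\tau)$. Every finite subset of this hull is linked. So $\alpha$ is linearly homotopic to the restriction of $\beta'$, which is null-homotopic. ∎

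**1.3. Random edges.** Fix $\lambda>0$ and put $\rho=1/\cosh\lambda$. For a *centre* $c\in\mathbf R$ and a *window* $T\ge3/4$, give the edge of $\mathbf Z$ with midpoint $x$ the weight

(1) $\quad w(x)=e^{-2\lambda|x-c|}\,(T-|x-c|)_+ .$

Finitely many edges have positive weight, and at least one does. Choose an edge with probability proportional to its weight. Call its even end $\xi$ and its odd end $\xi'$.

For $c\in\mathbf R^n$, make this choice independently in each coordinate. We get random points $\xi,\xi'\in\mathbf Z^n$ with $\|\xi-\xi'\|_\infty=1$, both at $\ell_\infty$-distance less than $T+1/2$ from $c$. Their joint law depends continuously on $(c,T)$.

**1.4. Lemma: The correlation bound.** For all mappings $F,G$ from $\mathbf Z^n$ to a euclidean space, and all $c,T$,

(1) $\quad \big|\mathbf E\langle F(\xi),G(\xi')\rangle-\langle\mathbf EF(\xi),\mathbf EG(\xi')\rangle\big|\le\rho\,\big(\operatorname{Var}F(\xi)\operatorname{Var}G(\xi')\big)^{1/2}.$

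**Proof.** Suppose first that $n=1$ and the functions are real. Let $v$ be an integer nearest to $c$, and let $H:\mathbf Z\to\mathbf R$ vanish at $v$. For $j\ge0$, put $h_j=H(v+j)$ and let $w_j$ be the weight of $\{v+j,v+j+1\}$. These edges have their midpoints to the right of $c$, so $w_j\le e^{-2\lambda}w_{j-1}$. Since $\rho-e^{-\lambda}=e^{-2\lambda}(e^\lambda-\rho)$, we get

$$e^{\lambda}w_j+e^{-\lambda}w_{j-1}\le\rho\,(w_j+w_{j-1})\qquad(j\ge1).$$

Using $2h_jh_{j+1}\le e^{\lambda}h_j^2+e^{-\lambda}h_{j+1}^2$ and $h_0=0$, it follows that

$$\sum_{j\ge0}2w_jh_jh_{j+1}\le\sum_{j\ge1}(e^{\lambda}w_j+e^{-\lambda}w_{j-1})h_j^2\le\rho\sum_{j\ge0}w_j(h_j^2+h_{j+1}^2).$$

The same holds to the left of $v$. Therefore

(2) $\quad \mathbf E\,(H(\xi)-H(\xi'))^2\ge(1-\rho)\,\mathbf E\,(H(\xi)^2+H(\xi')^2).$

Let $F(\xi)$ and $G(\xi')$ have mean $0$ and variance $1$. Take $H$ equal to $F$ on the even integers and $G$ on the odd ones, and subtract a constant to make $H(v)=0$. Then (2) gives $2-2\mathbf EF(\xi)G(\xi')\ge2(1-\rho)$. Applying this also to $-F$ proves (1) in this case.

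In other words, conditional expectation from $L^2(\xi_k)$ to $L^2(\xi'_k)$ is the orthogonal sum of the identity on constants and an operator of norm $\le\rho$. A tensor product of such operators has the same form, which proves (1) for all $n$ and real functions. For vector functions, sum over coordinates and apply Cauchy–Schwarz. ∎

**1.5. Narrow and wide windows.** Two values of $T$ will be the ends of our homotopies.

(a) Let $T=3/4$. Define $\varphi:\mathbf R\to\mathbf R$ to equal $v$ on $[v-1/4,v+1/4]$ for each integer $v$, and to be affine between these intervals. Let it act on $\mathbf R^n$ coordinatewise.

If $|c_k-v|\le1/4$, every edge of positive weight contains $v$. Otherwise there is just one such edge, and it contains $\varphi(c_k)$. Hence *the smallest face of the grid containing $\varphi(c)$ lies within $\ell_\infty$-distance $1$ of every possible value of $\xi$ and of $\xi'$.*

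(b) Let $T=L+1$. For any $c_k$, some edge outside $]0,L[$ has its midpoint within $(L+1)/2$ of $c_k$. Its weight is at least $e^{-\lambda(L+1)}T/2$, while the total weight is at most $2T/(1-e^{-2\lambda})$. So this edge is chosen with probability at least

(1) $\quad p_L=\tfrac14(1-e^{-2\lambda})\,e^{-\lambda(L+1)}.$

Hence, *for every centre $c$, both $\xi$ and $\xi'$ lie outside $]0,L[^n$ with probability at least $1-e^{-np_L}$.*

## 2. The logarithmic law

We prove matching bounds for nets and for continuous maps into spheres, and then treat arbitrary complexes. For $0<\theta<\pi/2$, let $\lambda(\theta)>0$ be the solution of $\cosh\lambda\cos\theta=1$.

**2.1. Theorem: The size of a non-trivial net.** Fix $0<\theta<\pi/2$.

(a) If $t_\theta\mathbf S^m$ has a non-trivial $n$-net of side $L$, for some $m$, then

$$n\le\frac{4\,e^{\lambda(\theta)(L+1)}}{1-e^{-2\lambda(\theta)}}.$$

(b) As $n\to\infty$, the complex $t_\theta\mathbf S^n$ has a non-trivial $n$-net of side $(1+o(1))(\log n)/\lambda(\theta)$.

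(c) Let $\delta_n$ be the supremum of those $\delta$ for which some essential map $S(\ell_\infty^n)\to\mathbf S^m$, for some $m$, takes points at distance $\le\delta$ to points at angle $\le\theta$. Then $\delta_n\log n\to2\lambda(\theta)$. The limit is the same if we allow only homeomorphisms onto $\mathbf S^{n-1}$.

The proof occupies 2.2–2.4.

**2.2. Averaging a net.** We prove (a). Use the random edges with any parameter $\lambda>\lambda(\theta)$, so that $\rho<\cos\theta$. For a net $a$ of side $L$, put

$$\mu(c,T)=\mathbf E\,a(\xi),\qquad\mu'(c,T)=\mathbf E\,a(\xi').$$

The unit vectors $a(\xi)$ and $a(\xi')$ always have inner product $\ge\cos\theta$, and their variances are at most $1$. By 1.4.1,

(1) $\quad\langle\mu(c,T),\mu'(c,T)\rangle\ge\cos\theta-\rho>0.$

So $\mu$ never vanishes. It is a homotopy in $\mathbf R^{m+1}\setminus0$, for $T$ running from $3/4$ to $L+1$.

At $T=3/4$, we have $\langle\mu(c,T),p\hat a(\varphi(c))\rangle\ge\cos\theta$ by 1.5(a). The first map of the homotopy is therefore linearly homotopic to $p\hat a\varphi$, and hence to $p\hat a$.

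Suppose that $np_L\ge1$. At $T=L+1$, we have $a(\xi)=*$ with probability at least $1-1/e$, by 1.5(b). So $\langle\mu(c,T),*\rangle\ge1-2/e>0$ for all $c$, and the last map is linearly homotopic to the constant $*$. By 1.2, the net is trivial.

A non-trivial net must thus have $np_L<1$. Letting $\lambda$ decrease to $\lambda(\theta)$ gives (a).

**2.3. An optimal net.** We prove (b). Fix $0<\kappa<\lambda(\theta)$. Define $\theta'<\theta$ by $\cos\theta'=1/\cosh\kappa$, and put $\eta=(\theta-\theta')/3$. Let $R$ be the least integer with $2e^{\kappa}\sqrt n\,e^{-\kappa R}\le\sin\eta$, so that $R=(\log n)/(2\kappa)+O(1)$. For $x\ne0$ put

$$h(x)=(\sinh\kappa x_1,\dots,\sinh\kappa x_n),\qquad u(x)=h(x)/|h(x)|.$$

We claim that

(1) $\quad\angle(u(x),u(y))\le\theta'+2\eta\qquad$ if $\|x-y\|_\infty\le1$ and $\|x\|_\infty,\|y\|_\infty\ge R$.

Choose signs $s_k$ with $s_kx_k\ge0$, and put $P_k=\frac12s_ke^{\kappa|x_k|}$ and $Q_k=\frac12s_ke^{\kappa|y_k|}$. The ratios $Q_k/P_k$ lie in $[e^{-\kappa},e^\kappa]$, so $P_k^2+Q_k^2\le2\cosh\kappa\,P_kQ_k$. Summing gives Kantorovich's inequality $\langle P,Q\rangle\ge|P||Q|/\cosh\kappa$. Thus $\angle(P,Q)\le\theta'$.

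Each coordinate of $h(x)-P$ and of $h(y)-Q$ is at most $e^\kappa$ in absolute value. (If $s_ky_k<0$, use $|y_k|\le1$.) Moreover $|P|,|Q|\ge\frac12e^{\kappa R}$. By the choice of $R$, the angles $\angle(h(x),P)$ and $\angle(h(y),Q)$ are at most $\eta$. This proves (1).

Let $\beta(t)$ equal $\pi$ for $t\le R+1$, decrease with slope $-\eta$ until it reaches $0$, and then stay at $0$. Define $g:\mathbf R^n\to\mathbf S^n$ by

$$g(x)=\big(\sin\beta(\|x\|_\infty)\,u(x),\ \cos\beta(\|x\|_\infty)\big),$$

with value the south pole for $\|x\|_\infty\le R+1$. By (1), points at distance $\le1$ go to points at angle $\le\theta'+3\eta=\theta$. So $a=g|_{\mathbf Z^n}$ is a net, based at the north pole, of side $2\lceil R+1+\pi/\eta\rceil$. This side is $(\log n)/\kappa+O(1)$.

Since $\langle u(x),x\rangle>0$, the map $g$ has degree $\pm1$. Since $\langle p\hat a(x),g(x)\rangle\ge\cos\theta$, the net is non-trivial. As $\kappa<\lambda(\theta)$ was arbitrary, (b) follows.

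**2.4. Continuous maps.** We prove (c). The map $u$ of 2.3 is a homeomorphism from the boundary of $[-R,R]^n$ onto $\mathbf S^{n-1}$. After rescaling, 2.3.1 says that it is admissible with $\delta=1/R$. Hence $\liminf\delta_n\log n\ge2\lambda(\theta)$.

Conversely, take $\kappa>\lambda>\lambda(\theta)$ and $L=\lceil(\log n)/\kappa\rceil$. With the parameter $\lambda$ we have $np_L\to\infty$. So, for large $n$,

(1) $\quad(1-e^{-np_L})\cos\theta>\rho.$

Suppose that $f:S(\ell_\infty^n)\to\mathbf S^m$ is admissible with $\delta=2\kappa/\log n$, which is at least $2/L$. Rescale its domain to $\partial[0,L]^n$. Then $f$ takes points at distance $\le1$ to points at angle $\le\theta$. We show that $f$ is null-homotopic.

Let $r:\mathbf R^n\to[0,L]^n$ be the coordinatewise truncation, which does not increase $\ell_\infty$-distances. Put $F=fr$ outside the open cube and $F=0$ inside it. Let $\mu(c,T)=\mathbf EF(\xi)$ and $\mu'(c,T)=\mathbf EF(\xi')$.

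The product $\langle F(\xi),F(\xi')\rangle$ is never negative, and it is at least $\cos\theta$ when both points are outside the open cube. By (1), 1.4.1 and 1.5(b), we have $\langle\mu,\mu'\rangle>0$ at $T=L+1$. Thus $\mu(\cdot,L+1)$ has no zero in $\mathbf R^n$.

Let $B$ be the boundary of $[-L-2,2L+2]^n$. For $c\in B$ and $T\le L+1$, both random points are always outside the open cube, so $\mu(c,T)\ne0$ as in 2.2.1. At $T=3/4$ we have $\langle\mu(c,T),F(\varphi(c))\rangle\ge\cos\theta$.

Hence $fr\varphi|_B$ is homotopic in $\mathbf R^{m+1}\setminus0$ to $\mu(\cdot,L+1)|_B$, which extends over the solid cube. Since $r\varphi:B\to\partial[0,L]^n$ is a homotopy equivalence, $f$ is null-homotopic. This completes the proof of 2.1. ∎

The Mazur map $x\mapsto(\operatorname{sign}(x_k)|x_k|^{1/2})_k$ is a homeomorphism $S(\ell_1^n)\to\mathbf S^{n-1}$, uniformly continuous independently of $n$. Therefore (c) answers Johnson's question: *there is no equi-uniformly continuous sequence of essential maps $S(\ell_\infty^n)\to S(\ell_1^n)$.*

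**2.5. Theorem: Nets in a complex.** Let $X$ be a simplicial complex, finite or not, of dimension at most $d$. If $n\ge(2d+4)^{2L+3}$, every $n$-net of side $L$ in $X$ is trivial.

**Proof.** Given such a net $a$, put $b(i)=a(\lfloor i/2\rfloor)$, coordinatewise. This net has side $2L$ and the same class as $a$, by 1.1. For each $i$, the set

$$\sigma(i)=\{b(j):\|j-i\|_\infty\le1\}$$

is linked, since it lies in the image under $a$ of one elementary cube.

Choose $\lambda$ with $\cosh\lambda=d+2$, so that $\rho=1/(d+2)$. For each vertex $v$ put

$$\alpha_v=\mathbf P(b(\xi)=v),\qquad q_v=\mathbf P(v\in\sigma(\xi')).$$

These numbers depend continuously on $(c,T)$. They satisfy $\sum\alpha_v=1$ and $\sum q_v\le d+1$. Call $v$ *heavy* if $q_v>1-\rho$.

*There is a heavy vertex.* The event defining $\alpha_v$ is contained in the one defining $q_v$. Applied to their indicators, 1.4.1 gives

$$\alpha_v(1-q_v)\le\rho\sqrt{\alpha_vq_v(1-q_v)},\qquad\text{whence}\qquad\alpha_v(1-q_v)\le\rho^2q_v.$$

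If no vertex were heavy, we would have $\alpha_v\le\rho q_v$ for all $v$. Summing would give $1\le(d+1)/(d+2)$.

*The heavy vertices form a linked set.* By the union bound, any $d+2$ or fewer of them lie together in $\sigma(\xi')$ with positive probability, and so are linked. As linked sets have at most $d+1$ elements, the claim follows.

We can therefore define $\mu(c,T)\in|X|$ by taking barycentric coordinates proportional to $(q_v-1+\rho)_+$. This is a homotopy, for $T$ running from $3/4$ to $2L+1$.

At $T=3/4$, every vertex of the smallest simplex containing $\hat b(\varphi(c))$ has $q_v=1$, by 1.5(a). So the first map is linearly homotopic to $\hat b\varphi$.

For the last map, note that $2\le e^\lambda<2d+4$. By 1.5.1,

$$np_{2L}\ge\tfrac3{16}(2d+4)^2>\log(d+2).$$

Hence $*$ is heavy for every $c$ at $T=2L+1$, and the last map is linearly homotopic to the constant $*$. ∎

## 3. Expanders and Property (H)

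The averaging argument needs only a distribution which is widely spread and on which all functions concentrate. Expanders provide one in any normed space that contains them.

**3.1. Definitions.** A real Banach space $X$ has *Property (H)* [KY] if there are:

- increasing finite-dimensional subspaces $V_n\subset X$, with dense union $V$;
- increasing finite-dimensional subspaces $W_n$ of a Hilbert space, with union $W$;
- a uniformly continuous map $\psi:S(V)\to S(W)$ which restricts to a homeomorphism, or more generally a map of degree one, $S(V_n)\to S(W_n)$ for every $n$.

For *rational Property (H)*, the degrees need only be non-zero. In either case the restrictions are essential, and this is all we shall use.

A finite graph $G$ has *constant $\gamma$ for* a normed space $Y$ if every mapping $F:G\to Y$, with mean $\bar F$, satisfies

(1) $\quad\dfrac1{|G|}\displaystyle\sum_{g\in G}\|F(g)-\bar F\|\le\gamma\max_{g\sim h}\|F(g)-F(h)\|.$

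An *expander family* is a sequence of connected graphs $G_k$ of bounded degree, with $|G_k|\to\infty$ and a uniform spectral gap. By the Poincaré inequality, applied in each coordinate, such graphs have a common constant $\gamma$ for Hilbert space.

**3.2. Proposition: Averaging over a graph.** Let $V,Y$ be finite-dimensional normed spaces, and let $f:S(V)\to S(Y)$ have modulus of continuity $\omega$. Let $G$ have constant $\gamma$ for $Y$, and let $\delta>0$ satisfy $\gamma(\delta+\omega(2\delta))<1/2$.

Suppose that $u:G\to V$ takes adjacent vertices to points at distance $\le\delta$, and that no ball of radius $2$ contains the images of more than half of the vertices. Then $f$ is null-homotopic.

**Proof.** Let $\chi$ be $0$ on $[0,1]$, affine on $[1,2]$ and $1$ afterwards. Put $F(x)=\chi(\|x\|)f(x/\|x\|)$, with $F(0)=0$. Outside the unit ball, radial projection is $2$-Lipschitz. Hence $\|x-y\|\le\delta$ implies $\|F(x)-F(y)\|\le\delta+\omega(2\delta)$.

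For $c\in V$, let $\mu(c)$ be the mean of $F(c+u(g))$ over $G$. At least half of these vectors have norm $1$. By 3.1.1,

$$\|\mu(c)\|\ge\tfrac12-\gamma(\delta+\omega(2\delta))>0.$$

So $\mu:V\to Y\setminus0$ is defined on a contractible space, and each map $x\mapsto\mu(tx)$ on $S(V)$ is null-homotopic. As $t\to\infty$, these maps converge uniformly to $f$. ∎

**3.3. Theorem: The expander obstruction.** Let $X$ have rational Property (H), and let $(G_k)$ be an expander family. There is a radius $R$ with the following property. For every $k$ and every $1$-Lipschitz mapping $u:G_k\to X$, some ball of radius $R$ contains the images of more than half of the vertices.

**Proof.** Let $\omega$ be the modulus of continuity of $\psi$, and $\gamma$ the common constant of the family for Hilbert space. Choose $\delta$ as in 3.2.

By density, there is a mapping $u'$ within $1/2$ of $u$ with values in some $V_n$. Then $\delta u'/2$ takes adjacent vertices to points at distance $\le\delta$. Since $\psi$ is essential on $S(V_n)$, Proposition 3.2 shows that more than half of the points $\delta u'(g)/2$ lie in a ball of radius $2$. Take $R=4/\delta+1/2$. ∎

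**3.4. Corollary: The question of Kasparov and Yu.**

(a) A Banach space with rational Property (H) has finite cotype. In particular, $c_0$ has neither form of the property.

(b) There is a finitely generated group which embeds coarsely in no Banach space with rational Property (H).

**Proof.** (a) By the Maurey–Pisier theorem [MP], a space without finite cotype contains a $2$-isomorphic copy of every $\ell_\infty^N$. The graph metric $d$ of $G_k$ embeds isometrically in $\ell_\infty^{|G_k|}$, by $g\mapsto(d(g,h))_h$. So there are mappings $u:G_k\to X$ with

$$\tfrac12d(g,h)\le\|u(g)-u(h)\|\le d(g,h).$$

As the degrees are bounded, a ball of radius $R$ contains a bounded number of image points. This contradicts 3.3 for large $k$.

(b) Osajda [Os] constructed a finitely generated group whose Cayley graph contains an expander family isometrically. A coarse embedding of this group is Lipschitz, and the preimages of balls of a given radius have bounded cardinality. After rescaling, this again contradicts 3.3. ∎

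**3.5. Other targets.** Lafforgue [La] constructed an expander family which has a common constant for each Banach space $Y$ of non-trivial type, and so for each uniformly convex space. Embed these graphs in $\ell_\infty^n$ and apply 3.2. It follows that there is no equi-uniformly continuous sequence of essential maps from $S(\ell_\infty^n)$ to the spheres of finite-dimensional subspaces of $Y$. Replacing the Hilbert space in 3.1 by such a space $Y$ would therefore not help for $c_0$.

## 4. The sphere of an arbitrary norm

We now show that a logarithm suffices for every norm. Throughout, $V=(\mathbf R^n,\|\cdot\|)$ with $n\ge4$.

**4.1. A scale of norms.** By John's theorem, we can choose coordinates so that $|x|\le\|x\|\le\sqrt n\,|x|$. On $\mathbf C^n$, put

$$\|z\|_0=\max_{t\in\mathbf R}\|\operatorname{Re}(e^{it}z)\|.$$

This complex norm extends $\|\cdot\|$, is invariant under conjugation, and satisfies $|z|/\sqrt2\le\|z\|_0\le\sqrt n\,|z|$. Let $\|\cdot\|_1$ be its dual norm for the bilinear pairing $z\cdot w=\sum z_kw_k$. Then $n^{-1}\|z\|_0\le\|z\|_1\le2\|z\|_0$.

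For $0<s<1$, let $\|z\|_s$ be the complex interpolation norm. It is the infimum of

$$\sup_{t\in\mathbf R}\max\big(\|F(it)\|_0,\|F(1+it)\|_1\big)$$

over bounded continuous functions $F$ on the closed strip $0\le\operatorname{Re}\zeta\le1$, holomorphic inside, with $F(s)=z$. These norms are invariant under conjugation. We use two standard facts, exactness and isometric duality ([BL], 4.1.2 and 4.5.2), which give

(1) $\quad n^{-s}\|z\|_0\le\|z\|_s\le2^s\|z\|_0,$

(2) $\quad$ the dual norm of $\|\cdot\|_s$ is $\|\cdot\|_{1-s}$.

By (2), $|z|^2=z\cdot\bar z\le\|z\|_{1/2}^2$. Dualising gives the opposite inequality, so $\|\cdot\|_{1/2}$ is the euclidean norm.

Call a holomorphic function $F$ on the open strip *admissible* if $\|F(\zeta)\|_{\operatorname{Re}\zeta}\le1$ and $F(\bar\zeta)=\overline{F(\zeta)}$ for all $\zeta$.

Every real $x$ with $\|x\|_s=1$ is the value at $s$ of an admissible function. Indeed, take a minimising sequence in the definition of $\|x\|_s$. The bound on the boundary of the strip also bounds $\|F(\zeta)\|_{\operatorname{Re}\zeta}$, by vertical translation. Montel's theorem gives a limit $F$, which we replace by $\frac12(F(\zeta)+\overline{F(\bar\zeta)})$.

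**4.2. Lemma: Extremal functions.** Fix $0<s\le1/2$, and let $\Sigma_s$ be the real unit sphere of $\|\cdot\|_s$. Each $x\in\Sigma_s$ is the value at $s$ of a unique admissible function $F_x$. The map $\Psi(x)=F_x(1/2)$ is an odd homeomorphism $\Sigma_s\to\mathbf S^{n-1}$, and

(1) $\quad|\Psi x-\Psi y|^2\le\dfrac4{\pi s}\,\|x-y\|_s.$

**Proof.** For $y\in\Sigma_s$, choose $y^*$ with $\|y^*\|_{1-s}=1$ and $y\cdot y^*=1$. Taking its real part, we may assume that $y^*$ is real. Let $G$ be admissible with $G(1-s)=y^*$. For any admissible $F$, the function

$$h(\zeta)=F(\zeta)\cdot G(1-\zeta)$$

is holomorphic and satisfies $|h|\le1$, by 4.1.2.

On the line $\operatorname{Re}\zeta=1/2$ we have $G(1-\zeta)=\overline{G(\zeta)}$. There $h$ is the hermitian product of two vectors of the euclidean unit ball. So $h\equiv1$ forces $F=G$ on this line, with unit values, and hence $F=G$ everywhere.

If $F(s)=y$, then $h(s)=1$, and $h\equiv1$ by the maximum principle. Thus $F_y=G$ is unique, and $\Psi y$ is a real unit vector. Uniqueness also shows that $\Psi$ is odd.

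Now take $F=F_x$. The harmonic function $U=1-\operatorname{Re}h$ is non-negative, and

$$U(s)=(y-x)\cdot y^*\le\|x-y\|_s,\qquad U(1/2)=\tfrac12|\Psi x-\Psi y|^2.$$

The map $\zeta\mapsto e^{i\pi\zeta}$ takes the strip to the upper half-plane. It sends $s$ and $1/2$ to points at hyperbolic distance $\log\cot(\pi s/2)$. By Harnack's inequality,

$$U(1/2)\le\cot(\pi s/2)\,U(s)\le\frac2{\pi s}\,U(s).$$

This proves (1), and with it the continuity of $\Psi$.

If $\Psi x=\Psi y$, then $h(1/2)=1$, so $h\equiv1$ and $F_x=F_y$. Hence $\Psi$ is injective. It is surjective, since an odd map between spheres of the same dimension has odd degree. ∎

**4.3. Theorem: A nonlinear John homeomorphism.** There is an odd homeomorphism $\Phi:S(V)\to\mathbf S^{n-1}$ with

(1) $\quad|\Phi x-\Phi y|^2\le7\log(2n)\,\|x-y\|.$

If an essential map from $S(\ell_\infty^n)$ to a euclidean sphere satisfies (1) with a constant $C_n$ in place of $7\log(2n)$, then $C_n\ge(1-o(1))(\log n)/(2\log(2+\sqrt3))$.

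**Proof.** Take $s=1/\log(2n)$, which is at most $1/2$, and put $\Phi(x)=\Psi(x/\|x\|_s)$. For $x,y\in S(V)$, 4.1.1 gives

$$\Big\|\frac x{\|x\|_s}-\frac y{\|y\|_s}\Big\|_s\le\frac{2\|x-y\|_s}{\|x\|_s}\le2(2n)^s\|x-y\|=2e\,\|x-y\|.$$

Now (1) follows from 4.2.1, since $8e/\pi<7$.

A map with constant $C_n$ takes points at distance $\le1/C_n$ to points at angle $\le\pi/3$. Since $\lambda(\pi/3)=\log(2+\sqrt3)$, the last assertion follows from 2.1(c). ∎

**4.4. Corollary: One map for all distributions.** Define the homeomorphism $\Theta:V\to\mathbf R^n$ by $\Theta(x)=\|x\|^{1/2}\Phi(x/\|x\|)$ and $\Theta(0)=0$. Then

(1) $\quad|\Theta x-\Theta y|\le\big(1+\sqrt{14\log(2n)}\big)\,\|x-y\|^{1/2}.$

Moreover, if $Z,Z'$ are independent with the same finitely supported law on $V$, there is a vector $c\in V$ such that

(2) $\quad\mathbf E\,|\Theta(c+Z)-\Theta(c+Z')|^2\ge\mathbf E\,\|Z-Z'\|.$

**Proof.** Let $\|x\|\ge\|y\|>0$. The normalised vectors are at distance at most $2\|x-y\|/\|x\|$. Therefore

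$$|\Theta x-\Theta y|\le\big(\|x\|^{1/2}-\|y\|^{1/2}\big)+\|y\|^{1/2}\big(14\log(2n)\,\|x-y\|/\|x\|\big)^{1/2},$$

which gives (1). The case $y=0$ is immediate.

By (1), the map $c\mapsto\mathbf E\,\Theta(c+Z)$ stays at bounded distance from $\Theta$. It thus has odd degree on large spheres, and vanishes at some $c$. For this $c$, the left side of (2) equals $2\,\mathbf E\|c+Z\|$, which is at least $\mathbf E\|Z-Z'\|$. ∎

Formulas (1) and (2) say that the square root of the metric of $V$ embeds in Hilbert space with quadratic average distortion $O(\sqrt{\log n})$. This is the theorem of [Na]. The corollary adds that the target can be taken $n$-dimensional, and that the embedding depends on the distribution only through a translation.

**4.5. What remains open.** We do not know whether 2.5 is sharp for a fixed finite complex, since the optimal nets of 2.3 lie in spheres of growing dimension. Nor do we know whether finite cotype, or the absence of expanders, implies Property (H), or whether 3.5 extends to all targets of finite cotype.

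## References

[AFV] M. Adamaszek, F. Frick, A. Vakili, *On homotopy types of Euclidean Rips complexes*, Discrete Comput. Geom. 58 (2017), 526–542.

[ANN] A. Andoni, A. Naor, A. Nikolov, I. Razenshteyn, E. Waingarten, *Hölder homeomorphisms and approximate nearest neighbors*, Proc. 59th IEEE FOCS (2018).

[BGL] B.M. Braga, C. Gartland, G. Lancien, P. Motakis, E. Pernecká, Th. Schlumprecht, *On the uniform continuity of homeomorphisms between the spheres of $\ell_\infty^k$ and $\ell_1^k$*, preprint.

[BH] S.G. Bobkov, C. Houdré, *Weak dimension-free concentration of measure*, Bernoulli 6 (2000).

[BL] J. Bergh, J. Löfström, *Interpolation spaces*, Springer, 1976.

[CK] D. Carranza, K. Kapulkin, *Discrete homotopy hypothesis for n-types*, arXiv:2602.19293.

[Da] M. Daher, *Homéomorphismes uniformes entre les sphères unité des espaces d'interpolation*, Canad. Math. Bull. 38 (1995).

[En] P. Enflo, *On a problem of Smirnov*, Ark. Mat. 8 (1969).

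[Gr] M. Grandis, *An intrinsic homotopy theory for simplicial complexes, with applications to image analysis*, Appl. Categ. Structures 10 (2002).

[Gv] M. Gromov, *Random walk in random groups*, Geom. Funct. Anal. 13 (2003).

[KY] G. Kasparov, G. Yu, *The Novikov conjecture and geometry of Banach spaces*, Geom. Topol. 16 (2012).

[La] V. Lafforgue, *Propriété (T) renforcée banachique et transformation de Fourier rapide*, J. Topol. Anal. 1 (2009).

[LMO] S. Lim, F. Mémoli, O.B. Okutan, *Vietoris–Rips persistent homology, injective metric spaces, and the filling radius*, Algebr. Geom. Topol. 24 (2024).

[MP] B. Maurey, G. Pisier, *Séries de variables aléatoires vectorielles indépendantes et propriétés géométriques des espaces de Banach*, Studia Math. 58 (1976).

[Na] A. Naor, *An average John theorem*, Geom. Topol. 25 (2021).

[Os] D. Osajda, *Small cancellation labellings of some infinite graphs and applications*, Acta Math. 225 (2020).

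[Oz] N. Ozawa, *A note on non-amenability of $B(\ell_p)$ for $p=1,2$*, Internat. J. Math. 15 (2004).

[Wi] H.S. Witsenhausen, *On sequences of pairs of dependent random variables*, SIAM J. Appl. Math. 28 (1975).
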